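\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\K{\mathcal K}
\def\B{\mathcal B}
\def\cS{\mathcal S}
\def\E{\mathcal E}
\def\A{\mathcal A}
\def\cP{\mathcal P}
\def\cZ{\mathcal Z}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\DD{\mathbb D}
\def\FF{\mathbb F}
\def\GG{\mathbb G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Well-posedness for 3-D hydraulic fracture]
{Well-posedness for the moving-front equations of a 3-D hydraulic fracture
with positive toughness}
\author{Claude}
\date{Autonomous unpublished manuscript}

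\subjclass{35R35, 35K65, 35R11, 74R10, 76D08}
\keywords{hydraulic fracture, free boundary problems, nonlocal thin-film
equation, degenerate parabolic equations, Hardy inequality}

\begin{document}

\begin{abstract}
We prove local well-posedness for the classical model of a planar hydraulic
fracture in a three-dimensional elastic solid. The opening $u$ solves
$u_t=\dv(u^3\nabla(-\Delta)^{1/2}u)+Q$ in an unknown planar domain, and vanishes
on the moving front like a prescribed multiple $K>0$ of the square root of the
distance. The equation is nonlocal, degenerate and of third order, the pressure
is unbounded, and the speed of the front is determined only implicitly. For an
initial crack bounded by any smooth Jordan curve, with no symmetry or smallness
assumption, we construct a unique solution which depends smoothly on the data,
without loss of derivatives. The front is smooth for positive times, and its
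speed obeys the tip asymptotics used in the engineering literature. The proof
has parallels with the treatment of the physical vacuum boundary by Coutand and Shkoller: we
multiply the pressure by the vanishing weight, divide again by means of a
Hardy-type inequality, and obtain the motion of the front as a trace of the
interior equation. For a straight front, the weighted problem is diagonalized by
the harmonic oscillator.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The hydraulic fracture equations in Eulerian variables}
A viscous fluid is pumped into a planar crack in an unbounded, impermeable
elastic solid. At time $t$ the crack occupies a bounded region $\Omega(t)$ of the
plane $\{z=0\}\subset\R^3$, with front $\Gamma(t)=\p\Omega(t)$. In suitable units,
the opening $u$ and the net fluid pressure $p$ satisfy (see \cite{De,PD,SS})
\begin{subequations}\label{hf}
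\begin{alignat}{2}
u_t&=\dv(u^3\nabla p)+Q&&\text{in }\Omega(t),\label{hf.a}\\
p&=(-\Delta)^{1/2}u&&\text{in }\Omega(t),\label{hf.b}\\
u&=0&&\text{in }\R^2\setminus\Omega(t),\label{hf.c}\\
\dist(\cdot,\Gamma(t))^{-1/2}u&\to K\qquad&&\text{at }\Gamma(t),\label{hf.d}\\
u^3\nabla p&\to0&&\text{at }\Gamma(t),\label{hf.e}\\
(\Omega(0),u(0))&=(\Omega,u_0),\label{hf.f}
\end{alignat}
\end{subequations}
with $u>0$ in $\Omega(t)$. Equation \eqref{hf.a} is the lubrication equation, with
a given injection rate $Q$. Equation \eqref{hf.b} expresses the elastic
equilibrium of the solid; equivalently, $p=-\p_zU$, where $U$ is the harmonic
extension of $u$ to $\R^3_+=\{z>0\}$. Condition \eqref{hf.d} is Griffith's
criterion, which sets the stress intensity factor equal to the toughness of the
solid. Condition \eqref{hf.e} says that no fluid crosses the front.

\subsection{The toughness singularity}
We assume that $K>0$. Then $u^2$ vanishes linearly at the front, as the square of
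the sound speed does at the physical vacuum boundary of a gas. The mobility
$u^3$ degenerates like $\dist^{3/2}$, and $p$ has a logarithmic singularity
wherever the front moves. No equation in \eqref{hf} prescribes the outward normal
speed $V$ of $\Gamma(t)$. It acts as a Lagrange multiplier for the constraint
\eqref{hf.d}.

\subsection{The reference domain $\Omega$}
Let $\Gamma=\p\Omega$ be a smooth Jordan curve. Near $\Gamma$ we use the signed
distance $x$, positive in $\Omega$, and the arc length $y\in\T=\R/|\Gamma|\mathbb Z$.
The Euclidean metric of $\R^3$ becomes
\[
g_0=dx^2+j(x,y)^2dy^2+dz^2,\qquad j=1-x\,\mathrm{curv}(y).
\]
We write $x+iz=\rho e^{i\theta}$, so that $\rho$ is the distance to $\Gamma$.
By the two scaling symmetries of \eqref{hf.a}--\eqref{hf.c}, we may and do assume
that $K=1$, and that these coordinates are valid for $\rho<5$, with
$\frac12\le j\le2$.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$
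on $[2,\infty)$. A function $\varphi=\sum_k\varphi_ke^{iky}$ on $\T$ is extended
away from $\Gamma$ by
\[
\E\varphi=\sum_k\chi(\kappa\rho)\,\varphi_ke^{iky},\qquad\kappa=(1+k^2)^{1/2}.
\]

\subsection{Fixing the domain}
We look for the front in the form $\Gamma(t)=\{x=-f(t,y)\}$. With $j_f=j(-f,y)$,
its inward unit normal has the components
\[
(N^x,N^y)=(j_f^2+f_y^2)^{-1/2}\,(j_f,\ f_y/j_f).
\]
In the coordinates $(x,y,z)$ we define
\begin{equation}\label{Phi}
\Phi_f(x,y,z)=\bigl(x-\E f+x\,\E(N^x-1),\ \ y+x\,\E N^y,\ \ z\bigr),
\end{equation}
and we extend $\Phi_f$ by the identity for $\rho\ge2$. On $\Gamma$, the map
$\Phi_f$ sends $\p_x$ to the unit normal of $\Gamma(t)$. Condition \eqref{hf.d}
therefore becomes linear, and we build it into the unknown by setting
\begin{equation}\label{ansatz}
\Omega(t)=\Phi_{f(t)}(\Omega),\qquad
v:=u\circ\Phi_f=\chi(x)\,x^{1/2}+\zeta,\qquad\psi=(f,\zeta).
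\end{equation}

\subsection{The phase space}
Fix an integer $m\ge1$, and write $H^s=H^s(\T)$. The weighted spaces
$\K^\gamma_s$ are defined in Section \ref{sec:not}. Near $\Gamma$, and for
integer $s$, the square of the norm of $\K^\gamma_s(\Omega)$ is
\[
\sum_{i\le m,\ |\alpha|\le s}\iint
\bigl|x^{|\alpha|}\nabla^\alpha\p_y^ib\bigr|^2\,x^{-2\gamma-1}\,dx\,dy .
\]
We set
\begin{gather*}
\cZ=\bigl\{\zeta=x\,\E\beta+\zeta_1:\ \beta\in H^{m+1/4},\
\zeta_1\in\K^{5/4}_3(\Omega)\bigr\},\\
E_1=H^{m+7/4}\times\cZ,\qquad E_0=H^{m+1/4}\times\K^{-1/4}_0(\Omega).
\end{gather*}
These are Hilbert spaces, and $E_1$ is dense in $E_0$.

\subsection{Main result}
\begin{theorem}[Existence and uniqueness]\label{main}
Let $Q\in C^\infty([0,\infty)\times\R^2)$. Suppose that
$u_0=\chi(x)x^{1/2}+\zeta_0$ with $\zeta_0\in\cZ$, and that $u_0>0$ in $\Omega$.
Then, for some $T>0$, there is a solution of \eqref{hf} on $[0,T]$ of the form
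\eqref{ansatz}, with
\begin{equation}\label{class}
\psi\in C([0,T];E_1)\cap C^1([0,T];E_0),\qquad\psi(0)=(0,\zeta_0).
\end{equation}
It is the only solution in this class, and it has the following properties.
\begin{enumerate}
\item The same $T$ serves for all initial states near $(0,\zeta_0)$ in $E_1$, and
$\psi\in C([0,T];E_1)$ depends smoothly on the initial state.
\item The front is smooth for positive times: $f\in C^\infty((0,T)\times\T)$.
\item The speed $V$ is continuous up to $t=0$. If $d_t=\dist(\cdot,\Gamma(t))$ and
$\mathbf n$ is the outward normal, then at the front
\begin{equation}\label{tip}
u=d_t^{1/2}+\pi V d_t+O(d_t^{5/4}),\qquad -u^2\nabla p\to V\mathbf n .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem applies to every positive $u_0=b_0d^{1/2}+b_1d$, where $d$ is a smooth
positive function on $\Omega$ equal to $x$ near $\Gamma$,
$b_0,b_1\in C^\infty(\overline\Omega)$, and $b_0=1$ on $\Gamma$. There is no
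further compatibility condition. By \eqref{tip}, the initial speed is
$b_1|_\Gamma/\pi$. If it is positive, then $\Omega(t)$ increases for small $t$, so
the solution also respects the irreversibility of fracture.
\end{remark}

\begin{remark}
The result is local in time. We do not treat zero toughness, point sources,
leak-off, or a lag between the fluid and the front. Condition \eqref{hf.d} is
imposed on the whole front, so we do not describe the arrest of a part of it.
\end{remark}

\subsection{History of prior results for hydraulic fracture}
\subsubsection{Special solutions and asymptotics}
Models of the form \eqref{hf} go back to Khristianovic and Zheltov and to
Geertsma and de Klerk \cite{GdK}; see the survey \cite{De}. Similarity solutions
were computed in \cite{SS,SD}. The expansion \eqref{tip} is known from formal
analysis of a steadily moving tip \cite{GDA}, and such expansions are used to
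locate the front in numerical schemes \cite{PD}. The response of the stress
intensity factor to a perturbation of a straight front was found by Rice
\cite{Ri}.

\subsubsection{Rigorous results}
The closest work is that of Imbert and Mellet, for a one-dimensional crack. In
\cite{IM1} they construct nonnegative weak solutions of a version of
\eqref{hf.a}--\eqref{hf.b} on a fixed interval, with no propagation criterion. In
\cite{IM2} they formulate the free boundary problem with toughness and construct
self-similar solutions. Weak solutions of related nonlocal thin-film equations
are studied in \cite{Ta,SV,Li}. Quasistatic growth under a spatially constant
pressure is treated in \cite{ADT}. We know of no earlier existence or uniqueness
theorem for the initial value problem \eqref{hf} with general data.

\subsection{History of prior results for degenerate free boundaries}
Well-posedness for a gas with a physical vacuum boundary is due to Coutand and
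Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}. For the local thin-film
equation, solutions with a moving contact line were constructed in weighted
spaces in \cite{GKO,Kn}. The prescribed contact angle in \cite{Kn} plays a role
similar to that of $K$.

\subsection{Outline of the paper and our methodology}
Our proof shares three features with the construction in \cite{CS} of solutions to a
degenerate parabolic problem. The unknown is multiplied by the vanishing weight,
which turns the degenerate equation into a Dirichlet problem. A higher-order
Hardy inequality, of which we use a version, permits division by that weight. The evolution of the boundary
is obtained by taking a trace of the interior equation.

Here the weighted unknown is $q=x^{1/2}p$, viewed as a function of $r=x^{1/2}$.
For a straight front, and at each tangential frequency, the lubrication operator
acts on $q$ as the harmonic oscillator with a Dirichlet condition. The map
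$u\mapsto q$ turns out to be a function of the same oscillator. Griffith's
criterion then reduces to one scalar equation for the speed, whose coefficient
has positive real part.

Section \ref{sec:not} defines the weighted spaces, which are of the type
introduced by Kondrat'ev \cite{Ko}. Section \ref{sec:hardy} proves the Hardy-type
inequality and an estimate for the pressure. In Section \ref{sec:fixed} we write
\eqref{hf} as an equation $\psi_t=\cF(t,\psi)$, with $\cF$ smooth from $E_1$ to
$E_0$. The map \eqref{Phi} is a Hanzawa transform \cite{Ha}, with a regularizing
extension as in \cite{La}. Section \ref{sec:flat} solves the problem for a
straight front. Section \ref{sec:lin} shows that the linearization of $\cF$
generates an analytic semigroup, by the usual method of local parametrices.
Section \ref{sec:proof} concludes by means of Lunardi's theorem \cite{Lu} and
Angenent's parameter trick \cite{An}.

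\section{Notation and weighted spaces}\label{sec:not}

\subsection{The weight and the tangential derivative}
Outside $\{\rho\le4\}$ we redefine $\rho$ to be smooth, larger than $4$, and
constant near infinity. We put $d=\rho|_\Omega$ and $Z=\chi(\rho/2)\p_y$. The flow
of $Z$ preserves $\rho$, $z$ and $\Omega$. Indices $A,B$ run over $x,y,z$ (over
$x,y$ in the plane) and are summed when repeated. We write
\[
\Delta_0=\p_x^2+\p_y^2+\p_z^2,\qquad S=\re\,(x+iz)^{1/2}.
\]
Thus $S=x_+^{1/2}$ on $\{z=0\}$, and $\p_zS=\p_z\p_xS=0$ on $\{z=0,\ x>0\}$.

\subsection{Dyadic norms}
Let $O$ be $\R^3_+$ or $\Omega$. Let $\mathcal C=\{1<\rho<3,\ |y|<1\}$, with $z>0$
in the first case and with $z=0$, $x>0$ in the second. For $n\ge0$, $y_0\in\T$ and
a function $b$ on $O$, set $b^{n,y_0}(x,y,z)=b(2^{-n}x,\,y_0+2^{-n}y,\,2^{-n}z)$.
For real $s\ge0$ define
\[
[b]_{n,s}=\bigl\|y_0\mapsto b^{n,y_0}\bigr\|_{H^m(\T;H^s(\mathcal C))},\qquad
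[b]_{-1,s}=\sum_{i\le m}\|Z^ib\|_{H^s(O\cap\{\rho>2\})},
\]
and
\[
\|b\|_{\K^\gamma_s}^2=\sum_{n\ge-1}4^{n\gamma}[b]_{n,s}^2,\qquad
\|b\|_{\B^\gamma_s}=\sup_{n\ge-1}2^{n\gamma}[b]_{n,s}.
\]
We omit $s$ when a statement holds for every $s$. The following facts are obtained
by applying the corresponding facts about $H^s(\mathcal C)$ for each $n$, together
with $H^1(\T)\subset L^\infty$.
\begin{itemize}
\item[(K1)] $\nabla$ maps $\K^\gamma_s$ to $\K^{\gamma-1}_{s-1}$,
$\rho^\sigma\K^\gamma_s=\K^{\gamma+\sigma}_s$, and $\K^\gamma_s\subset\B^\gamma_s$.
On bounded sets, $\B^{\gamma'}_{s'}\subset\K^\gamma_s$ if $\gamma'>\gamma$ and
$s'\ge s$. This embedding is compact if also $s'>s$.
\item[(K2)] If $\max(s,s')\ge2$, multiplication is bounded from
$\B^{\gamma}_{s}\times\K^{\gamma'}_{s'}$ to $\K^{\gamma+\gamma'}_{\min(s,s')}$.
\item[(K3)] For $s>0$, restriction maps $\K^\gamma_{s+1/2}(\R^3_+)$ to
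$\K^\gamma_s(\Omega)$. Elements of $\K^\gamma_s(\Omega)$ have extensions in
$\K^\gamma_{s+1/2}(\R^3_+)$, of bounded support, that vanish on the rest of the
plane and depend linearly and continuously on the data.
\item[(K4)] Elements of $\B^\gamma_2$ are $O(\rho^\gamma)$. So are elements of
$\B^\gamma_1(\Omega)$ near $\Gamma$, since the norm controls the mixed derivative
$\p_x\p_y$.
\end{itemize}

\subsection{Spaces of functions with a trace on the front}
For $0<\sigma<1$ we set
\[
\cS^\sigma_s=\E H^{m+\sigma}\oplus\K^\sigma_s,\qquad\tr(\E\varphi+b)=\varphi .
\]
On $\Omega$ we also need the Hilbert spaces
\begin{align*}
\FF&=x^{-1/2}\E H^{m+1/4}\oplus\K^{-1/4}_0=d^{-1/2}\cS^{1/4}_0,\\
\DD&=x^{-1/2}\E H^{m+7/4}\oplus x\,\E H^{m+1/4}\oplus\K^{5/4}_3,\\
\GG&=\bigl(x^{-1}\E H^{m+1/4}\bigr)\nabla x\oplus\K^{-3/4}_1 .
\end{align*}
They will contain, respectively, the two sides of \eqref{hf.a}, the Eulerian
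variations of $u$, and the pressure gradient.

\section{A Hardy-type inequality and some useful lemmas}\label{sec:hardy}

\subsection{Extensions from the front}
\begin{lemma}\label{mult}
Let $\Psi(x,z)$ be smooth away from the origin and supported in $\{\rho\le2\}$, with
$|\p^\alpha\Psi|\le C_\alpha\rho^{\gamma'-|\alpha|}$ for all $\alpha$. Then
\[
\varphi\mapsto\sum_k\Psi(\kappa x,\kappa z)\,\varphi_ke^{iky}
\]
is bounded from $H^{m+\gamma'}$ to $\B^{\gamma'}$, and from $H^{m+\gamma}$ to
$\K^\gamma$ for every $\gamma<\gamma'$. Its restriction to $\{\rho>\varepsilon\}$ has
finite rank for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Since $\kappa\rho\le2$ on the support of the $k$th term, applying $\rho\nabla$
produces a sum of the same type. It is therefore enough to take $s=0$. Use
Parseval's identity, together with
$|\Psi(\kappa x,\kappa z)|\le C(\kappa\rho)^{\gamma'}$ and
$\int_0^{2/\kappa}(\kappa\rho)^{2\gamma'}\rho^{-2\gamma-1}d\rho=C\kappa^{2\gamma}$.
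Only the frequencies $\kappa\le2/\varepsilon$ contribute for $\rho>\varepsilon$.
\end{proof}

In particular, $\cS^\sigma_s\subset\B^0_s$.

\subsection{The Hardy-type inequality}
The next lemma is a version of \cite[Lemma 3.1]{CS} for fractional powers of the
distance to a curve.

\begin{lemma}\label{hardy}
Let $0<\sigma<1$ and $s\ge1$. Then $b\in\cS^\sigma_s$ if and only if
$\nabla b\in\K^{\sigma-1}_{s-1}$ and $Z^ib\in L^2(\{\rho>1\})$ for $i\le m$, with
equivalent norms. In particular, such a function with zero trace satisfies
$b/\rho^\sigma\in\K^0_s$.
\end{lemma}

\begin{proof}
Lemma \ref{mult} gives $\nabla\E\varphi\in\K^{\sigma-1}$ for
$\varphi\in H^{m+\sigma}$, which proves one direction. For the converse, we work in
$\{\rho<3\}$ with the Fourier coefficients $b_k$, and with the measure
$d\rho\,d\theta/\rho$ (or $dx/x$ if $O=\Omega$). Since $\sigma>0$, the angular mean
of $b_k$ has a limit $\varphi_k$ as $\rho\to0$. The classical Hardy inequality in
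$\rho$ and the Poincar\'e inequality in $\theta$ give
\[
\int_{\kappa\rho<2}\rho^{-2\sigma}|b_k-\varphi_k|^2
\le C\int_{\rho<3}\rho^{2-2\sigma}|\nabla_{x,z}b_k|^2 .
\]
For $\kappa\rho>1$ we have
$\rho^{-2\sigma}|b_k|^2\le\rho^{2-2\sigma}\kappa^2|b_k|^2$. The integral of the last
expression is controlled by $\p_yb$ if $k\neq0$, and by the norm of $b$ on
$\{\rho>1\}$ if $k=0$. Comparing the two bounds on $\{1<\kappa\rho<2\}$ controls
$\kappa^{2\sigma}|\varphi_k|^2$. Multiplying by $\kappa^{2m}$ and summing, we obtain
$\varphi\in H^{m+\sigma}$ and $b-\E\varphi\in\K^\sigma_0$. The gradient of
$b-\E\varphi$ lies in $\K^{\sigma-1}_{s-1}$, so $b-\E\varphi\in\K^\sigma_s$.
\end{proof}

\begin{corollary}\label{alg}
If $s'\ge\max(s,2)$, multiplication is bounded from
$\cS^\sigma_{s'}\times\cS^\sigma_s$ to $\cS^\sigma_s$. For integer $s\ge2$, and on
bounded sets, composition with a smooth function is a smooth map of
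$\cS^\sigma_s$. Both operations commute with $\tr$.
\end{corollary}

\begin{proof}
A product with a factor in $\K^\sigma$ is covered by (K2). The gradient of
$\E\varphi\,\E\tilde\varphi$ lies in $\K^{\sigma-1}$ by (K2), so Lemma \ref{hardy}
applies to it. Composition with a smooth function $h$ is a smooth map of the
algebra $\B^0_s$, and $\nabla h(b)=h'(b)\nabla b$, so Lemma \ref{hardy} applies
again. The trace is the limit as $\rho\to0$.
\end{proof}

\subsection{The Dirichlet problem and the pressure}
Let $\zeta=x\E\beta+\zeta_1\in\cZ$, extended by zero to the plane. Let
$G\in\K^{-3/4}_{3/2}(\R^3_+)$ be supported in a fixed bounded set. We denote by
$\cP[\zeta,G]$ the finite-energy solution of
\[
\Delta W=G\ \text{ in }\R^3_+,\qquad W=\zeta\ \text{ on }\{z=0\}.
\]

\begin{lemma}\label{dir}
On bounded sets, $W=\cP[\zeta,G]$ satisfies
\begin{equation}\label{Wclass}
W\in\K^{3/4}_{7/2},\qquad Z\nabla W\in\K^{-3/4}_{3/2}.
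\end{equation}
The function $P=-\p_zW|_\Omega$ satisfies
\begin{equation}\label{Pclass}
\nabla P-\frac{\E\beta}{\pi x}\,\nabla x\in\K^{-3/4}_1 ,
\end{equation}
so that $\nabla P\in\GG$. All these norms are bounded by those of $\zeta$ and $G$.
The same holds in $\{\rho<3\}$ for the operator $\Delta_0-1$ on
$\R\times\T\times\R_+$, with data supported in $\{\rho\le2\}$.
\end{lemma}

\begin{proof}
{\bf Step 1. The case $\zeta=0$.}
For $m=s=0$, the space $\K^{-3/4}_s(\R^3_+)$ is $L^2$ with the weight
$\rho^{-1/2}$, which belongs to the Muckenhoupt class $A_2(\R^3)$.
Calder\'on--Zygmund operators are bounded on $L^2$ with an $A_2$ weight \cite{CF}.
After odd reflection, this gives $\nabla^2W\in L^2(\rho^{-1/2})$.

On each rescaled piece $\mathcal C$, we apply the local elliptic estimate to
$W-cz$, choosing the constant $c$ so that
$\|W-cz\|_{L^2}\le C\|\nabla^2W\|_{L^2}$ on a slightly larger piece. This bounds
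$\nabla^2W$ in $H^{3/2}$ by $G$ in $H^{3/2}$ and $\nabla^2W$ in $L^2$. Summing gives
$\nabla^2W\in\K^{-3/4}_{3/2}$ for $m=0$. Next, $ZW$ vanishes on the plane and solves
$\Delta ZW=ZG+[\Delta,Z]W$, where $[\Delta,Z]$ is of second order with smooth,
compactly supported coefficients. Induction gives the same conclusion for every
$m$.

By Lemma \ref{hardy}, $\nabla W\in\cS^{1/4}_{5/2}\subset\K^{-1/4}_{5/2}$ on bounded
sets. Since $W=0$ on the plane, the Poincar\'e inequality on each piece gives
$W\in\K^{3/4}_{7/2}$. Finally, \eqref{Pclass} follows from (K3).

\smallskip\noindent
{\bf Step 2. Extension of $\zeta$.}
By (K3), $\zeta_1$ has an extension in $\K^{5/4}_{7/2}$. Its Hessian lies in
$\K^{-3/4}_{3/2}$, so it satisfies \eqref{Wclass} and contributes only to the
remainder in \eqref{Pclass}. To extend $x\E\beta$, we use the harmonic function
\[
S_1=x\Bigl(1-\frac\theta\pi\Bigr)-\frac z\pi\log\rho,
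\]
whose boundary value is $x_+$. Put
$\mathcal T\beta=\sum_k\kappa^{-1}(\chi S_1)(\kappa x,\kappa z)\beta_ke^{iky}$, where
$\chi=\chi(\rho)$. Since $S_1=O(\rho|\log\rho|)$, and $(\p_x^2+\p_z^2)(\chi S_1)$
vanishes for $\rho<1$, Lemma \ref{mult} shows that $\mathcal T\beta$ satisfies
\eqref{Wclass} and that $\Delta\mathcal T\beta\in\K^{-3/4}$. On $\Omega$,
\[
-\p_z\mathcal T\beta=\frac1\pi\sum_k\chi(\kappa x)(1+\log\kappa x)\,\beta_ke^{iky},
\]
which satisfies \eqref{Pclass}, again by Lemma \ref{mult}. We subtract the two
extensions from $W$ and apply Step 1.

For $\Delta_0-1$, Step 1 is applied after localization by smooth cutoffs. The
resulting lower-order terms are controlled by the unweighted $H^2$ estimate. The
rest of the proof is unchanged.
\end{proof}

\section{The equations on the reference domain}\label{sec:fixed}

Besides $E_1$ we use the weaker space
\[
E_*=H^{m+3/2}\times\K^{3/4}_2(\Omega).
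\]
Since $\cZ\subset\B^1_3$, the embedding $E_1\subset E_*$ is compact by (K1).

\subsection{The metric}
Let $g=\Phi_f^*g_0$, and let $\Delta_g$ be its Laplace--Beltrami operator.

\begin{lemma}\label{metric}
Let $\sigma\in\{\frac12,\frac34\}$, and let $f$ be small in $H^{m+1+\sigma}$. Then
$\Phi_f$ is a $C^1$ diffeomorphism of $\overline{\R^3_+}$, smooth away from $\Gamma$,
and $D\Phi_f-I\in\cS^\sigma$. Moreover,
\begin{equation}\label{coef}
\begin{gathered}
\Delta_g=\Delta+c^{AB}\p_A\p_B+c^A\p_A,\qquad c^{AB}=g^{AB}-g_0^{AB},\\
c^{yy}\in\cS^\sigma,\qquad c^{AB}\in\K^\sigma\ \text{ for }(A,B)\ne(y,y),\qquad
c^A\in\K^{\sigma-1}.
\end{gathered}
\end{equation}
These coefficients are supported in $\{\rho\le2\}$, depend smoothly on $f$, and
vanish for $f=0$.
\end{lemma}

\begin{proof}
The map $f\mapsto N\in H^{m+\sigma}$ is smooth. By Lemma \ref{mult}, the functions
$\p_x\E f$ and $\p_z\E f$ lie in $\K^\sigma$, and so does $x\nabla\E\varphi$ for
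$\varphi\in H^{m+\sigma}$. Hence $D\Phi_f-I\in\cS^\sigma$, and the traces of
$\p_x\Phi_f$, $\p_y\Phi_f$ and $\p_z\Phi_f$ are
\[
(N^x,N^y,0),\qquad(-f_y,1,0),\qquad(0,0,1).
\]
By (K4), $\Phi_f$ is $C^1$-close to the identity. Corollary \ref{alg} gives
$g^{AB}-g_0^{AB}\in\cS^\sigma$. The three vectors above are orthogonal, and the
first and third have unit length. Thus only $c^{yy}$ can have a nonzero trace, and
the other $c^{AB}$ lie in $\K^\sigma$. The coefficients $c^A$ contain one derivative
of $g$.
\end{proof}

\subsection{The pressure}
\begin{proposition}\label{press}
Let $\psi=(f,\zeta)\in E_1$ with $f$ small. Define $u$ by \eqref{ansatz}, and let
$P(\psi)=\bigl((-\Delta)^{1/2}u\bigr)\circ\Phi_f$ on $\Omega$. Then $P(\psi)$
satisfies \eqref{Pclass}, and $\psi\mapsto\nabla P(\psi)\in\GG$ is smooth.
\end{proposition}

\begin{proof}
We seek $U\circ\Phi_f$ in the form $\chi S+\cP[\zeta,G]$, where $\chi=\chi(\rho)$.
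The equation $\Delta U=0$ becomes
\begin{equation}\label{Geq}
G+(\Delta_g-\Delta)\cP[\zeta,G]=-\Delta_g(\chi S).
\end{equation}
We have $\chi S\in\B^{1/2}$, $\p_y(\chi S)=0$ and $\Delta(\chi S)\in\B^{-1/2}$. By
\eqref{coef} with $\sigma=\frac34$, and by (K2), the right-hand side of
\eqref{Geq} lies in $\K^{-3/4}_{3/2}$.

Now let $W$ satisfy \eqref{Wclass}. Then $\nabla^2W\in\K^{-5/4}_{3/2}$,
$\nabla W\in\K^{-1/4}_{5/2}$ and $\p_y^2W\in\K^{-3/4}_{3/2}$. Already with
$\sigma=\frac12$, \eqref{coef} and (K2) give
\begin{equation}\label{weakpert}
\|(\Delta_g-\Delta)W\|_{\K^{-3/4}_{3/2}}\le C\|f\|_{H^{m+3/2}}\|W\|,
\end{equation}
where $\|W\|$ is the sum of the norms in \eqref{Wclass}. This operator depends
smoothly on $f\in H^{m+3/2}$. Therefore \eqref{Geq} is solved by a Neumann series,
and $G$ depends smoothly on $\psi$. The resulting $U$ is harmonic, has finite
energy, and has boundary value $u$.

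On $\Omega$ we have $\p_z\Phi_f=(0,0,1)$ and $\p_z(\chi S)=0$. Hence
$P=-\p_z\cP[\zeta,G]$, and Lemma \ref{dir} applies.
\end{proof}

\subsection{The lubrication equation and its trace}
We now restrict $\Phi_f$ and $g$ to the plane. For $(\xi,\eta)\in E_0$, let $Y[\xi]$
be the vector field obtained by differentiating $\Phi_f$ with respect to $f$ in the
direction $\xi$ and multiplying by $(D\Phi_f)^{-1}$. For $\omega\in\GG$, set
\[
M(\psi)(\xi,\eta)=\eta-Y[\xi]^A\p_Av,\qquad
\cL(\psi)\omega=|g|^{-1/2}\p_A\bigl(|g|^{1/2}v^3g^{AB}\omega_B\bigr).
\]
By the chain rule, \eqref{hf.a}--\eqref{hf.b} read
\begin{equation}\label{fixed}
M(\psi)\psi_t=\cL(\psi)\nabla P(\psi)+Q\circ\Phi_f\qquad\text{in }\Omega .
\end{equation}

\begin{proposition}\label{ML}
For $\psi\in E_*$ with $f$ small, the operators $M(\psi):E_0\to\FF$ and
$\cL(\psi):\GG\to\FF$ are bounded, and $Q\circ\Phi_f\in\K^{-1/4}_0$. All three depend
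smoothly on $\psi\in E_*$, and $M(\psi)$ is invertible. If
$\omega-x^{-1}\E\varphi\,\nabla x\in\K^{-3/4}_1$, then
\begin{equation}\label{traces}
\tr\bigl(d^{1/2}M(\psi)(\xi,\eta)\bigr)=\tfrac12N^x\xi,\qquad
\tr\bigl(d^{1/2}\cL(\psi)\omega\bigr)=\tfrac12\varphi .
\end{equation}
\end{proposition}

\begin{proof}
Write $v=d^{1/2}a$. Then $a=\chi(x)+d^{-1/2}\zeta\in\cS^{1/4}_2$ and $\tr a=1$.
Hence $d^{1/2}\nabla v\in\cS^{1/4}_1$, with trace $\frac12\nabla x$.

The variation $\dot N$ of $N$ in the direction $\xi\in H^{m+1/4}$ lies in
$H^{m-3/4}$, so $x\E\dot N\in\K^{1/4}$ by Lemma \ref{mult}. The variation of
$\Phi_f$ therefore lies in $\cS^{1/4}$ and has trace $(-\xi,0)$. By Lemma
\ref{metric}, $Y[\xi]\in\cS^{1/4}$, and taking the scalar product with $N$ gives
$\tr Y[\xi]^x=-N^x\xi$. Corollary \ref{alg} now yields the bound for $M$ and the
first identity in \eqref{traces}. The operator $M$ is the identity on
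$\K^{-1/4}_0$, and it acts on the quotient $H^{m+1/4}$ by multiplication by the
positive function $\frac12N^x$. It is thus invertible.

Next, by \eqref{coef} and Corollary \ref{alg}, near $\Gamma$ we have
\[
|g|^{1/2}v^3g^{xB}\omega_B=x^{1/2}h,\qquad
|g|^{1/2}v^3g^{yB}\omega_B\in\K^{3/4}_1,
\]
where $h\in\cS^{1/4}_1$ and $\tr h=\varphi\tr|g|^{1/2}$. Since
$\p_x(x^{1/2}h)-\frac12x^{-1/2}h\in\K^{-1/4}_0$, we obtain the claims for $\cL$.
Finally, $Q\circ\Phi_f\in\B^0\subset\K^{-1/4}_0$. All the operations used are
smooth by Corollary \ref{alg}.
\end{proof}

Consequently, \eqref{fixed} is equivalent to
\begin{equation}\label{ode}
\psi_t=\cF(t,\psi):=M(\psi)^{-1}\bigl(\cL(\psi)\nabla P(\psi)+Q(t)\circ\Phi_f\bigr),
\end{equation}
and $\cF$ is a smooth map from a neighborhood of $(0,\psi_0)$ in
$[0,\infty)\times E_1$ to $E_0$, where $\psi_0=(0,\zeta_0)$. By \eqref{Pclass} and
\eqref{traces}, the trace of \eqref{fixed} is the equation of motion of the front:
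\begin{equation}\label{speed}
V=N^xf_t=\beta/\pi .
\end{equation}

\section{The linear problem for a straight front}\label{sec:flat}

In this section and the next, all spaces are complexified. On the half cylinder
$(0,\infty)\times\T$, for integer $s$, we give $\K^\gamma_s$ the squared norm
\[
\sum_k\kappa^{2m}\sum_{i+l\le s}\int_0^\infty
\bigl|(x\p_x)^i(\kappa x)^lb_k\bigr|^2x^{-2\gamma-1}dx .
\]
We define $\DD_1$ and $\FF_1$ by the same formulas as $\DD$ and $\FF$, using these
norms. For functions supported in $\{x\le2\}$, the new norms are equivalent to the
old ones. Let $\Lambda=(1-\p_x^2-\p_y^2)^{1/2}$ act on functions extended by zero
to $\R\times\T$, and set
\[
\A_1w=\bigl(-\p_xx^{3/2}\p_x+x^{3/2}(1-\p_y^2)\bigr)\Lambda w\qquad\text{for }x>0 .
\]

\begin{proposition}\label{flat}
The operator $\A_1:\DD_1\to\FF_1$ is bounded. For $\re\lambda\ge0$, the operator
$\lambda+\A_1$ is invertible, and
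\begin{equation}\label{res}
\|w\|_{\DD_1}+|\lambda|\,\|w\|_{\FF_1}\le C\|(\lambda+\A_1)w\|_{\FF_1}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Scaling.}
On the $k$th Fourier mode, the substitution $x\to x/\kappa$ turns $\A_1$ into
$\kappa^{3/2}$ times the operator for $\kappa=1$. It turns the norms of $\DD_1$ and
$\FF_1$ into $\kappa^{m+5/4}$ and $\kappa^{m-1/4}$ times the norms for $\kappa=1$. We
may therefore take $\kappa=1$, so that $\Lambda=(1-\p_x^2)^{1/2}$.

\smallskip\noindent
{\bf Step 2. The harmonic oscillator.}
Put $x=r^2$, so that $\K^{-1/4}_0=L^2(dr)$, and let $\langle\cdot,\cdot\rangle$ be the
scalar product of this space. Let $H=-\p_r^2+4r^2$, with the Dirichlet condition at
$r=0$. A direct computation gives
\begin{equation}\label{osc}
\bigl(-\p_xx^{3/2}\p_x+x^{3/2}\bigr)p=\tfrac14\bigl(-\p_r^2+4r^2\bigr)(rp).
\end{equation}
The eigenvalues of $H$ are $\omega_n=8n+6$, $n\ge0$. Its normalized eigenfunctions
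are given in terms of Laguerre polynomials by
\[
h_n=c_n\,re^{-r^2}L_n^{1/2}(2r^2),\qquad c_n^2=\frac{4\sqrt2\,n!}{\Gamma(n+3/2)}.
\]

In the parabolic coordinates $x+iz=(r+i\tilde r)^2$, the half plane $\{z>0\}$ is
the quadrant $r,\tilde r>0$. The equation $(\p_x^2+\p_z^2-1)W=0$ becomes
\[
\bigl(\p_r^2+\p_{\tilde r}^2-4r^2-4\tilde r^2\bigr)W=0 .
\]
It has the finite-energy solutions $h_n(r)\tilde h_n(\tilde r)$, where $\tilde h_n$
is the decaying solution of $\tilde h''=(4\tilde r^2+\omega_n)\tilde h$ with
$\tilde h(0)=1$. They vanish on $\{z=0,\ x<0\}$. Since $\p_{\tilde r}=2r\p_z$ on
$\{\tilde r=0\}$, we find that
\[
r\Lambda h_n=\tfrac12\ell_nh_n,\qquad
\ell_n=-\tilde h_n'(0)=\min_{\tilde h(0)=1}\int_0^\infty
\bigl(\tilde h'^2+(4\tilde r^2+\omega_n)\tilde h^2\bigr)d\tilde r .
\]
The last formula shows that $\ell_n\simeq\omega_n^{1/2}$. With \eqref{osc}, this gives
\[
\A_1h_n=\alpha_nh_n,\qquad\alpha_n=\omega_n\ell_n/8\simeq(n+1)^{3/2}.
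\]
By density, $\A_1$ acts diagonally on the domain $D(H^{3/2})$.

The space $D(H^{3/2})$ consists of the restrictions of the odd functions $\eta$ with
$r^l\p_r^i\eta\in L^2(\R)$ for $i+l\le3$. The space $\K^{5/4}_3$ is defined by
$r^{i+2l-3}\p_r^i\eta\in L^2(0,\infty)$ for $i+l\le3$. These conditions agree for
large $r$. If $\eta\in D(H^{3/2})$, then $\eta(0)=\eta''(0)=0$, so the higher-order
Hardy inequality gives $r^{i-3}\p_r^i(\eta-\eta'(0)r)\in L^2(0,1)$ for $i\le3$. Hence
\begin{equation}\label{shubin}
D(H^{3/2})=\K^{5/4}_3\oplus\mathbb C\,\chi(x)x^{1/2}.
\end{equation}

\smallskip\noindent
{\bf Step 3. The two singular elements.}
Let $e=x^{-1/2}e^{-x}$ and $w_*=x\chi(x)$. Since
$e-\chi x^{-1/2}+\chi x^{1/2}\in\K^{5/4}_3$, it follows from \eqref{shubin} that
\begin{equation}\label{dom}
\DD_1=\bigl\{\xi e+\eta:\ \eta\in\mathbb Cw_*+D(H^{3/2}),\ \eta'(0)=\xi\bigr\},
\qquad\FF_1=\mathbb Ce\oplus L^2(dr).
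\end{equation}
The constraint $\eta'(0)=\xi$ is the linearized Griffith criterion. It contains
Rice's formula \cite{Ri}.

With $\nu$ the variable dual to $x$, the Fourier transform of $e$ is
$\sqrt\pi(1+i\nu)^{-1/2}$. That of $\Lambda e$ is therefore
$\sqrt\pi(1-i\nu)^{1/2}$. So $\Lambda e$ is supported in $\{x\le0\}$, and $\A_1e=0$.

For large $|\nu|$, the transform of $\Lambda w_*$ is $-|\nu|^{-1}$ plus a symbol of
order $-3$. Thus, near $0$, the function $\Lambda w_*-\pi^{-1}\log|x|$ is $C^1$, and
its second derivative is $O(|\log|x||)$. Also, $\Lambda w_*$ and its derivatives
decay exponentially. It follows that
\[
\A_1w_*=-\frac e{2\pi}+G_*,\qquad G_*\in L^2(dr).
\]
This proves that $\A_1$ is bounded.

We write $b_n=\langle b,h_n\rangle$, also when $b=e$. We test \eqref{osc} for
$p=\Lambda w_*$ with $h_n$. There are no boundary terms, because
$rp=O(r|\log r|)$ and $(rp)'=O(|\log r|)$. Using the symmetry of $\Lambda$ in
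$L^2(dx)$, we get
\begin{equation}\label{wstar}
\alpha_n(w_*)_n=-\frac{e_n}{2\pi}+(G_*)_n .
\end{equation}
Finally, $L_n^{1/2}=\sum_{l\le n}L_l^{-1/2}$ and
$L^{1/2}_n(0)=\Gamma(n+3/2)/(n!\,\Gamma(3/2))$. These identities give
$e_n=c_n\sqrt{\pi/8}$ and
\begin{equation}\label{four}
h_n'(0)\,e_n=4,\qquad e_n\simeq(n+1)^{-1/4}.
\end{equation}

\smallskip\noindent
{\bf Step 4. The equation for the speed.}
We solve $(\lambda+\A_1)w=F$, where $F=\varphi e+G$ with $G\in L^2(dr)$. Write
$w=\xi e+\eta$ as in \eqref{dom}, with $\eta-2\pi Vw_*\in D(H^{3/2})$. By
\eqref{wstar}, the equation is equivalent to
\begin{equation}\label{sys}
\lambda\xi-V=\varphi,\qquad(\lambda+\alpha_n)\eta_n=G_n-Ve_n\quad(n\ge0).
\end{equation}
Since $\eta\in D(H)$, we have $\xi=\eta'(0)=\sum_nh_n'(0)\eta_n$. By \eqref{four},
\begin{equation}\label{Veq}
V\Bigl(1+4\sum_n\frac\lambda{\lambda+\alpha_n}\Bigr)
=\sum_n\frac{\lambda\,h_n'(0)\,G_n}{\lambda+\alpha_n}-\varphi .
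\end{equation}
Let $L=1+|\lambda|$. For $\re\lambda\ge0$ we have
$|\lambda+\alpha_n|\simeq|\lambda|+(n+1)^{3/2}$ and
$\re\frac\lambda{\lambda+\alpha_n}\ge\bigl|\frac\lambda{\lambda+\alpha_n}\bigr|^2$.
Therefore
\[
\re\Bigl(1+4\sum_n\frac\lambda{\lambda+\alpha_n}\Bigr)\ge cL^{2/3},\qquad
\sum_n\Bigl|\frac{\lambda h_n'(0)}{\lambda+\alpha_n}\Bigr|^2\le CL,\qquad
\sum_n\Bigl|\frac{\lambda e_n}{\lambda+\alpha_n}\Bigr|^2\le CL^{1/3}.
\]
Hence \eqref{Veq} determines $V$, and $|V|\le CL^{-1/6}\|F\|_{\FF_1}$. Then
\eqref{sys} determines $\eta$, and $\xi=\eta'(0)$. Moreover,
\[
|\lambda\xi|+\|\lambda\eta\|_{L^2(dr)}\le C\bigl(\|F\|_{\FF_1}+L^{1/6}|V|\bigr)
\le C\|F\|_{\FF_1}.
\]
By \eqref{wstar} and \eqref{sys},
\[
\alpha_n(\eta-2\pi Vw_*)_n=G_n-\lambda\eta_n-2\pi V(G_*)_n .
\]
So $\eta-2\pi Vw_*$ does belong to $D(H^{3/2})$, with norm at most $C\|F\|_{\FF_1}$.
This proves existence, uniqueness and \eqref{res}.
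\end{proof}

\section{The linearization at the initial state}\label{sec:lin}

We write $T_1\equiv T_2$ when $T_1-T_2$ is a compact operator. We call an operator
{\it $\varepsilon$-small} if it is the sum of a compact operator and an operator of
norm at most $\varepsilon$.

\subsection{The principal part}
Define
\[
M_\flat(\xi,\zeta)=\zeta+\tfrac12x^{-1/2}\E\xi,\qquad
\mathcal G\xi=-(\Delta_0-1)(\E\xi\,\p_xS).
\]
Then $M_\flat$ is an isomorphism from $E_1$ to $\DD$, and from $E_0$ to $\FF$. By
Lemma \ref{mult}, $\mathcal G$ is bounded from $H^{m+7/4}$ to $\K^{-3/4}$. For
$w=M_\flat(\xi,\zeta)\in\DD$ we set
\[
\Pi w=-\p_z\cP[\zeta,\mathcal G\xi]\big|_\Omega,\qquad
\A w=-\dv(u_0^3\nabla\Pi w)=-\cL(\psi_0)\nabla\Pi w .
\]
By Lemma \ref{dir} and Proposition \ref{ML}, $\A:\DD\to\FF$ is bounded.

\begin{lemma}\label{principal}
As operators from $E_1$ to $E_0$, $\ D_\psi\cF(0,\psi_0)\equiv-M_\flat^{-1}\A M_\flat$.
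\end{lemma}

\begin{proof}
By Proposition \ref{ML}, the derivatives of $M$, $\cL$ and $Q\circ\Phi_f$ factor
through the compact embedding $E_1\subset E_*$. Hence
\[
D_\psi\cF(0,\psi_0)\equiv M(\psi_0)^{-1}\cL(\psi_0)\nabla DP(\psi_0).
\]
The variation of $\Phi_f$ at $f=0$ in the direction $\xi$ is the vector field
$X=-\E\xi\,\p_x+x\E\xi_y\,\p_y$. Therefore
\[
(M_\flat-M(\psi_0))(\xi,\eta)=X(u_0-x^{1/2}).
\]
This expression is bounded from $\xi\in H^m$ to $\K^{-1/4}_0$, so it is compact on
$E_0$. We may thus replace $M(\psi_0)^{-1}$ by $M_\flat^{-1}$.

Since $\Delta_gW=\bigl(\Delta(W\circ\Phi_f^{-1})\bigr)\circ\Phi_f$, the variation of
$\Delta_g$ is $-[\Delta,X]$. Let $U_0$ be the harmonic extension of $u_0$. Then
\[
DP(\psi_0)(\xi,\zeta)=-\p_z\cP\bigl[\zeta,\ [\Delta,X]U_0\bigr].
\]
It remains to show that $\xi\mapsto[\Delta,X]U_0-\mathcal G\xi$ is compact from
$H^{m+7/4}$ to $\K^{-3/4}_{3/2}$. The function $U_0-\chi S$ satisfies
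\eqref{Wclass}, so by \eqref{weakpert} its contribution is bounded on $H^{m+3/2}$.
Replacing $\chi S$ by $S$ is a change of finite rank. Next,
\[
[\Delta_0,X]S=\Delta_0XS=\mathcal G\xi-\E\xi\,\p_xS,
\]
and
\begin{equation}\label{lapdiff}
\Delta-\Delta_0=(j^{-2}-1)\p_y^2+j^{-1}j_x\,\p_x-j^{-3}j_y\,\p_y .
\end{equation}
In $[\Delta-\Delta_0,X]S$ the terms containing $\p_x^2S$ cancel. What remains is
$\p_xS$ multiplied by a combination, with smooth coefficients, of $\E\xi$,
$\nabla\E\xi$ and $x\p_y^2\E\xi$. These three functions are bounded in $\B^0$ by
$\|\xi\|_{H^{m+1}}$, and $\p_xS\in\K^{-3/4}$ on $\{\rho\le2\}$. This proves the lemma.
\end{proof}

\subsection{Localization}
Let $\delta>0$ be small. Choose smooth functions $\vartheta_1,\vartheta_2$ on $\Omega$
with $\vartheta_1^2+\vartheta_2^2=1$, such that $\vartheta_1$ is a fixed function of
$d/\delta$ which equals $1$ for $d\le\delta$ and $0$ for $d\ge2\delta$. Near the front
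we compare $\A$ with $\A_1$. In the interior we compare it with
\[
\A_2=\mu\,(1-\Delta)^{3/2}\quad\text{on }\R^2,
\]
where $\mu=\phi u_0^3+1-\phi$, and $\phi\in C_c^\infty(\Omega;[0,1])$ equals $1$ for
$d\ge\delta/2$. Let $\FF_2$ and $\DD_2$ be the spaces of functions $w$ such that
$Z^iw$, for $i\le m$, belongs to $L^2(\R^2)$ and to $H^3(\R^2)$, respectively.

The operator $\A_2$ is self-adjoint and strictly positive on $L^2(\mu^{-1})$, with
domain $H^3$. Its iterated commutators with $Z$, up to order $m$, are bounded from
$H^3$ to $L^2$. By induction on the number of tangential derivatives, the conclusion
of Proposition \ref{flat} also holds for $\A_2:\DD_2\to\FF_2$, with a constant that
depends on $\delta$.

\begin{lemma}\label{local}
The operators
\[
\A\vartheta_i-\vartheta_i\A_i:\DD_i\to\FF,\qquad
\vartheta_i\A-\A_i\vartheta_i:\DD\to\FF_i
\]
are compact for $i=2$. For $i=1$ they are $\varepsilon(\delta)$-small, where
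$\varepsilon(\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
{\bf Step 1. Commutators.}
The commutator of a pseudodifferential operator with $Z$ has the same order as the
operator. The usual calculus and Rellich's theorem therefore remain valid in our
norms away from $\Gamma$.

If $w=0$ for $x\le\delta/4$, then $\xi=0$ and $\Pi w=(-\Delta)^{1/2}w$. This is smooth
near $\Gamma$, and its commutator with a cutoff is of order zero. If $w$ is supported
in $\{x\le\delta/2\}$, then both data of $\cP[\zeta,\mathcal G\xi]$ are smooth for
$\rho>\delta/2$. So $\Pi w$ is smooth there, with all derivatives bounded by
$\|w\|_\DD$. Splitting a general $w$ into two such parts gives
$[\A,\vartheta_i]\equiv0$.

The kernels of $\Lambda$ and $(1-\Delta)^{3/2}$ are smooth off the diagonal and decay
exponentially. The same splitting thus gives $[\A_i,\vartheta_i]\equiv0$. It also
gives $(1-\hat\vartheta_i)\A_i\vartheta_i\equiv0$ for any cutoff $\hat\vartheta_i$ equal
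to $1$ near the support of $\vartheta_i$. We are left with estimating
$(\A-\hat\vartheta_i\A_i)\vartheta_i$.

\smallskip\noindent
{\bf Step 2. The interior.}
Take $\hat\vartheta_2$ supported in $\{d>\delta/2\}$. Since
$\Pi\vartheta_2=(-\Delta)^{1/2}\vartheta_2$, the operators $\A\vartheta_2$ and
$\hat\vartheta_2\A_2\vartheta_2$ have the same third-order part. Their difference is
compact.

\smallskip\noindent
{\bf Step 3. The front.}
Let $w=M_\flat(\xi,\zeta)$ be supported in $\{x\le2\delta\}$, and let
$\hat\vartheta=\chi(\rho/3\delta)$. Let $W_\flat$ be the finite-energy solution of
\[
(\Delta_0-1)W_\flat=\mathcal G\xi\ \text{ in }\R\times\T\times\R_+,\qquad
W_\flat=\zeta\ \text{ on }\{z=0\}.
\]
Then $W_\flat+\E\xi\,\p_xS$ is square integrable, is annihilated by $\Delta_0-1$, and
has boundary value $w$. Hence $\Lambda w=-\p_zW_\flat$ for $x>0$. By Lemma \ref{dir},
$W_\flat$ satisfies \eqref{Wclass} and $\nabla\Lambda w\in\GG$ in $\{\rho<3\}$, with
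bounds independent of $\delta$.

The difference $\cP[\zeta,\mathcal G\xi]-\hat\vartheta W_\flat$ has the boundary value
\[
(1-\hat\vartheta)\zeta=-\tfrac12(1-\hat\vartheta)x^{-1/2}\E\xi,
\]
which is of finite rank in $w$. Its Laplacian is
\[
(1-\hat\vartheta)\mathcal G\xi-[\Delta,\hat\vartheta]W_\flat
-\hat\vartheta(\Delta-\Delta_0+1)W_\flat .
\]
The first term is of finite rank. The terms with at most one derivative of $W_\flat$
lie in $\K^{-1/4}_{5/2}$, so they are compact in $\K^{-3/4}_{3/2}$. By
\eqref{lapdiff}, the only other term is $\hat\vartheta(j^{-2}-1)\p_y^2W_\flat$, and its
norm is at most $C\delta\|w\|_\DD$. By Lemma \ref{dir}, the map
$w\mapsto\nabla(\Pi w-\hat\vartheta\Lambda w)\in\GG$ is $C\delta$-small.

The commutator of $\hat\vartheta$ with $\dv(u_0^3\nabla\,\cdot\,)$, applied to
$\Lambda w$, is compact. So is the term $\hat\vartheta x^{3/2}\Lambda w$ of
$\hat\vartheta\A_1w$. It remains to compare
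\[
\hat\vartheta\,j^{-1}\p_A\bigl(j\,u_0^3\,g_0^{AB}\p_B\Lambda w\bigr)
\qquad\text{with}\qquad
\hat\vartheta\,\p_A\bigl(x^{3/2}\p_A\Lambda w\bigr).
\]
The functions $j^{\pm1}-1$ and $x^{-3/2}u_0^3-1$ belong to $\K^{1/4}_2$ near $\Gamma$.
After multiplication by $\chi(x/6\delta)$, their norms are bounded by tails of
convergent series, and so tend to zero with $\delta$. By (K2), the difference of the
two expressions has norm $o(1)\|w\|_\DD$ in $\K^{-1/4}_0$.

Finally, multiplication by $\vartheta_1$ is $C$-small on $\DD$, $\FF$, $\DD_1$ and
$\FF_1$, and between the corresponding curved and flat spaces, with $C$ independent
of $\delta$. Indeed, it is uniformly bounded on the components in $\K^\gamma_s$, and
$1-\vartheta_1$ has finite rank on the other components. Applying the above to
$\vartheta_1w$ completes the proof.
\end{proof}

\subsection{The resolvent estimate}
\begin{proposition}\label{sect}
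Let $\mathbb A=D_\psi\cF(0,\psi_0)$. For $\re\lambda\ge0$ and $|\lambda|$ large,
$\lambda-\mathbb A:E_1\to E_0$ is invertible, and
\[
\|\psi\|_{E_1}+|\lambda|\,\|\psi\|_{E_0}\le C\|(\lambda-\mathbb A)\psi\|_{E_0}.
\]
In particular, $\mathbb A$ generates an analytic semigroup on $E_0$, with domain
$E_1$.
\end{proposition}

\begin{proof}
Let $R_i(\lambda)=(\lambda+\A_i)^{-1}:\FF_i\to\DD_i$. These operators are bounded
uniformly in $\lambda$, and they are $O(|\lambda|^{-1})$ as operators on $\FF_i$. Two
consequences follow as $|\lambda|\to\infty$. First, $R_i(\lambda)F\to0$ in $\DD_i$ for
$F\in\DD_i$, and by density for all $F\in\FF_i$. Second, $R_i(\lambda)F_\lambda\to0$
weakly in $\DD_i$ whenever $F_\lambda$ is bounded in $\FF_i$. Thus the product of
$R_i(\lambda)$ with a compact operator, on either side, tends to zero in norm.

Set $R(\lambda)=\sum_i\vartheta_iR_i(\lambda)\vartheta_i$. Then
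\begin{align*}
(\lambda+\A)R(\lambda)&=I+\sum_i(\A\vartheta_i-\vartheta_i\A_i)R_i(\lambda)\vartheta_i
&&\text{on }\FF,\\
R(\lambda)(\lambda+\A)&=I+\sum_i\vartheta_iR_i(\lambda)(\vartheta_i\A-\A_i\vartheta_i)
&&\text{on }\DD .
\end{align*}
By Lemma \ref{local}, the terms with $i=2$ tend to zero in norm. The upper limit of
the norms of the terms with $i=1$ is at most $C\varepsilon(\delta)$, where $C$ is
independent of $\delta$, because $\vartheta_1$ is $C$-small and $\A_1$ does not depend
on $\delta$. Fix $\delta$ with $C\varepsilon(\delta)<\frac12$. For large $|\lambda|$, both
right-hand sides are invertible. So $(\lambda+\A)^{-1}:\FF\to\DD$ exists and is
uniformly bounded. The equation then shows that it is $O(|\lambda|^{-1})$ on $\FF$.

By the first paragraph, applied now to $(\lambda+\A)^{-1}$, these properties persist
under compact perturbations of $\A$. Lemma \ref{principal} concludes the proof.
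\end{proof}

\section{Proof of Theorem \ref{main} (The Main Result)}\label{sec:proof}

\subsection{Existence and dependence on the data}
We use the following form of Lunardi's theorem
\cite[Theorem 8.1.1 and Section 8.3]{Lu}; see also \cite{An}.

\begin{theorem}\label{lunardi}
Let $E_1\subset E_0$ be Banach spaces, with a dense continuous embedding. Let $\cF$
be a smooth map from a neighborhood of $(0,\psi_0)$ in $[0,\infty)\times E_1$ to
$E_0$. Suppose that $D_\psi\cF(0,\psi_0)$ generates an analytic semigroup on $E_0$,
with domain $E_1$. Then there is $T>0$ such that, for all $\psi(0)$ near $\psi_0$ in
$E_1$, the equation $\psi_t=\cF(t,\psi)$ has a solution in
$C([0,T];E_1)\cap C^1([0,T];E_0)$. As an element of $C([0,T];E_1)$, this solution
depends smoothly on $\psi(0)$, and locally on any parameters on which $\cF$ depends
smoothly.
\end{theorem}

(The solution is obtained by the contraction principle in a space of weighted
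H\"older functions of time, which gives the smooth dependence.) By Section
\ref{sec:fixed} and Proposition \ref{sect}, Theorem \ref{lunardi} applies to
\eqref{ode}. This gives a solution in the class \eqref{class}, and assertion (1).

The function $a=d^{-1/2}v$ is continuous on $[0,T]\times\overline\Omega$ and positive
at $t=0$. It stays positive if $T$ is small. Thus $u=v\circ\Phi_f^{-1}$, extended by
zero, is positive in $\Omega(t)$ and satisfies \eqref{hf.a}--\eqref{hf.c} and
\eqref{hf.f}.

\subsection{The behavior at the front}
If $\varphi\in H^{5/4}$, then $\E\varphi=\varphi+O(\rho^{3/4})$. Together with Lemma
\ref{metric} and (K4), this gives $D\Phi_f=\tr D\Phi_f+O(\rho^{3/4})$. The curve
$\Gamma(t)$ is $C^2$, and $\tr\p_x\Phi_f$ is its unit normal. Therefore
\[
d_t\circ\Phi_f=x+O(x^{7/4}),\qquad v=x^{1/2}+\beta x+O(x^{5/4}).
\]
By \eqref{Pclass} and (K4), $x\p_xP\to\beta/\pi$ and $x\p_yP\to0$ as $x\to0$. In view
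of \eqref{speed}, these relations prove \eqref{tip}, and hence \eqref{hf.d} and
\eqref{hf.e}. Since $\beta\in C([0,T];H^{m+1/4})$, the speed is continuous. This
proves (3).

\subsection{Uniqueness}
The resolvent estimate of Proposition \ref{sect} is stable under small perturbations
of the operator. Decreasing $T$, we may assume that it holds for
$D_\psi\cF(t,\psi(t))$ for all $t\in[0,T]$. Let $\tilde\psi$ be another solution in the
class \eqref{class}. Let $t_0$ be the largest time up to which $\tilde\psi=\psi$, and
suppose that $t_0<T$. For $t>t_0$ close to $t_0$, the difference
$\omega=\tilde\psi-\psi$ solves
\[
\omega_t-D_\psi\cF(t_0,\psi(t_0))\,\omega=B(t)\omega,\qquad\omega(t_0)=0,
\]
where $\|B(t)\|_{E_1\to E_0}\to0$ as $t\to t_0$. Generators of analytic semigroups on
Hilbert spaces have maximal $L^2$ regularity \cite{dS}. Hence
\[
\|\omega\|_{L^2(t_0,t_1;E_1)}\le C\sup_{[t_0,t_1]}\|B\|\ \|\omega\|_{L^2(t_0,t_1;E_1)},
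\]
with $C$ independent of $t_1\le T$. Thus $\omega=0$ on an interval beyond $t_0$, which
is a contradiction.

\subsection{Smoothness of the front}
Let $\Xi_\tau$ be the flow of $Z$, and put
$\psi^\tau=(f(\cdot+\tau),\ \zeta\circ\Xi_\tau)$. This flow commutes with $\E$ and
leaves $\chi(x)x^{1/2}$ invariant. Therefore $\psi^\tau$ solves an equation
$\psi^\tau_t=\cF^\tau(t,\psi^\tau)$. Here $\cF^\tau$ is constructed as in Section
\ref{sec:fixed}, with $\Xi_\tau^*g_0$ in place of $g_0$ and $Q\circ\Xi_\tau$ in place
of $Q$.

The metric $\Xi_\tau^*g_0$ depends smoothly on $\tau$ and is Euclidean outside a
bounded set. It equals $dx^2+j(x,y+\tau)^2dy^2+dz^2$ for $\rho\le2$, and $\p_z$ is its
unit normal on the plane. Its difference from $g_0$ thus has the structure
\eqref{coef}, with support in $\{\rho\le4\}$. The proofs in Section \ref{sec:fixed}
show that $\cF^\tau(t,\psi)$ is smooth in $(\tau,t,\psi)$ for small $\tau$.

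The generator $Z(f,\zeta)=(f_y,Z\zeta)$ is bounded from $E_1$ to $E_0$. For
$(\tau_1,\tau_2)$ near $(1,0)$, the function $\hat\psi(t)=\psi(\tau_1t)^{\tau_2t}$ solves
\[
\hat\psi_t=\tau_1\cF^{\tau_2t}(\tau_1t,\hat\psi)+\tau_2Z\hat\psi,\qquad
\hat\psi(0)=\psi_0 .
\]
By uniqueness and Theorem \ref{lunardi}, after decreasing $T$, the function
$\hat\psi\in C([0,T];E_1)$ depends smoothly on $(\tau_1,\tau_2)$. In particular,
$f(\tau_1t,\,y+\tau_2t)$ is a smooth function of $(\tau_1,\tau_2)$ for each $(t,y)$.
For $t>0$, this says that $f$ is smooth near $(t,y)$. This proves (2), and completes
the proof of Theorem \ref{main}. \qed

\end{document}
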